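# The moonshine vertex algebra has exactly Monster symmetry in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the automorphism group scheme of the self-dual integral form of the moonshine module $V^\natural$ is the constant Monster group over $\mathbb Z$. In particular its automorphism group is finite and simple over every field. We also prove that this integral form is generated by its weight two part, and that it is the only self-dual integral form of $V^\natural$. The Griess algebra behaves differently: its automorphism group is the Monster in odd characteristic, but is infinite in characteristic 2.

## 1. Introduction

### Previous results

Over $\mathbb C$, the group $\operatorname{Aut}V^\natural$ is the Monster $\mathbb M$. This is due to Frenkel, Lepowsky and Meurman [FLM], building on Griess [G] and Tits [T]. Carnahan [C22] gave a short vertex-algebraic proof that this group is finite and simple, and Höhn and Seysen [HS] computed its order directly. Han [H] proved that all derivations of a simple, rational, $C_2$-cofinite vertex operator algebra of CFT type are inner, which gives finiteness whenever the weight one space vanishes. All of these results are in characteristic zero.

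For a subring $R\subset\mathbb C$, an *$R$-form* of $V^\natural$ is a graded $R$-submodule which contains $\mathbf 1$, is closed under all products $a_nb$, and in each weight is the $R$-span of a $\mathbb C$-basis. It is *self-dual* if each graded piece equals its dual under the invariant bilinear form normalized by $(\mathbf 1,\mathbf 1)=1$. After work of Borcherds–Ryba [BR] and Dong–Griess [DG], Carnahan [C19] constructed an $\mathbb M$-stable self-dual $\mathbb Z$-form. **We fix such a form $V=\bigoplus V_n$.** It gives a moonshine vertex algebra $V\otimes R$ over every commutative ring $R$.

Automorphism group schemes have been determined for lattice vertex algebras by Carnahan and Kobayashi [CK]; see [GMP] for general representability results. Vertex algebras can acquire exceptional automorphisms in characteristics 2 and 3 [GL]. For $V\otimes k$ with $k$ of positive characteristic, to our knowledge only the inclusion $\mathbb M\subset\operatorname{Aut}(V\otimes k)$ was known.

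### New results

As in [CK], automorphisms of vertex algebras are required to preserve the grading. We do not assume that they fix the conformal vector $\omega$. Over $\mathbb C$ this is automatic, since $\omega/2$ is the identity of the Griess algebra.

**Theorem A.** *The functor $R\mapsto\operatorname{Aut}_R(V\otimes R)$ is the constant group scheme $\mathbb M$ over $\mathbb Z$. In particular, $\operatorname{Aut}_R(V\otimes R)=\mathbb M$ for every nonzero commutative ring $R$ without nontrivial idempotents. Over any field $k$, the vertex algebra $V\otimes k$ has no nonzero degree-preserving derivation.*

The case $R=\mathbb C$, which we take as known, contains the main theorem of [C22].

**Theorem B.** *$V$ is generated by $V_2$ as a vertex algebra over $\mathbb Z$.*

**Theorem C.** *Let $k=\overline{\mathbb F}_p$. The automorphism group scheme of the Griess algebra $V_2\otimes k$, with its product and bilinear form, is $\mathbb M$ if $p$ is odd and $\mathbb M\times\mathbb G_a$ if $p=2$.*

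**Theorem D.** *$V$ is the only self-dual $\mathbb Z$-form of $V^\natural$.*

Theorem D assumes neither symmetry nor positivity. Thus self-duality alone forces an integral form to have Monster symmetry.

### Method

The usual arguments over $\mathbb C$ rely on orbifold representation theory, which we cannot use modulo $p$. We replace it by two direct arguments: a generation theorem for orbifolds of the Leech lattice vertex algebra (§4), and a rigidity argument based on expansion in the graph of minimal vectors (§5).

We borrow from [C22] the use of an elementary abelian group whose nontrivial elements are all conjugate. We borrow from [C19] the use of orbifolds of different orders at different primes. Theorem D adapts the standard proof of uniqueness of stable reduction in geometric invariant theory.

Unlike [C22], we freely use known facts about $\mathbb M$. We invoke the classification of finite simple groups once, in Proposition 6.1, to identify the finite group that appears. Finiteness, the absence of derivations, and Theorems B and D do not use that proposition.

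## 2. Notation and quoted facts

Fix a prime $p$ and an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$. Let $\mathcal O\subset\mathbb C$ be the resulting valuation ring, with residue field $k=\overline{\mathbb F}_p$. Put
$$\ell=2\ \text{ if $p$ is odd},\qquad \ell=3\ \text{ if }p=2 .$$
Thus $\ell$ is invertible in $\mathcal O$, and taking eigenspaces of an abelian $\ell$-group commutes with reduction to $k$. In a phrase "$a$, resp. $b$", the first entry refers to $\ell=2$ and the second to $\ell=3$.

### The Leech lattice

Let $\Lambda$ be the Leech lattice and $\Delta$ its set of $196560$ vectors of norm 4. Let $\sigma$ be a fixed-point-free isometry of order $\ell$. Put $\mathfrak h=\Lambda\otimes k$ and $\bar\Lambda=\Lambda/(1-\sigma)\Lambda$. We use the following standard facts [ATLAS, CS, DGS, J, W1].

**(L1)** $\Delta$ generates $\Lambda$. It contains the vectors $f_i\pm f_j$ $(i\ne j)$ for an orthogonal basis $f_1,\dots,f_{24}$ of $\Lambda\otimes\mathbb Z[1/2]$.

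**(L2)** Call $\alpha,\beta\in\Delta$ adjacent if $(\alpha,\beta)=2$. This graph is connected of valency $4600$, and adjacent vertices have $891$ common neighbours. On even functions its adjacency operator has eigenvalues $4600,\,1000,\,76,\,-20$, with multiplicities $1,\,299,\,17250,\,80730$.

**(L3)** The stabilizer $Co_2$ of $\alpha\in\Delta$ is irreducible on $\alpha^\perp/\langle\alpha\rangle$, computed in $\Lambda/2\Lambda$.

**(L4)** The centralizer $H$ of $\sigma$ in $Co_0$ is $Co_0$, resp. $6.Suz$. It is transitive on $\Delta$ and irreducible on each eigenspace of $\sigma$ in $\mathfrak h$. Its orbits on $\bar\Lambda\setminus\{0\}$ have lengths $98280,\,8386560,\,8292375$, resp. $65520,\,465920$.

The minimal norm of $(1-\sigma)\Lambda$ is at least 12, and for $\alpha\in\Delta$ the average over $i$ of $|\lambda-\sigma^i\alpha|^2$ is $|\lambda|^2+4$. Hence:
$$\text{the only vectors of norm}\le6\text{ in }\alpha+(1-\sigma)\Lambda\text{ are the }\sigma^i\alpha.\tag{1}$$
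So the image $\bar\Delta\subset\bar\Lambda\setminus\{0\}$ of $\Delta$ has $196560/\ell$ elements.

**(L5)** The Cayley graph of $\bar\Lambda$ with connection set $\bar\Delta$ is strongly regular, with nontrivial eigenvalues $4072,-24$, resp. $639,-90$ (see [BV], and the check after (M3) below). Two distinct vertices therefore have $4600$ or $552$, resp. $8559$ or $8010$, common neighbours.

### The lattice vertex algebra

Let $V_{\Lambda,\mathbb Z}$ be the standard integral form of the lattice vertex operator algebra $V_\Lambda$, and put $V_{\Lambda,R}=V_{\Lambda,\mathbb Z}\otimes R$. This form is self-dual, is stable under $O(\hat\Lambda)$, and is generated by the vectors $e^\lambda$ [B, DG, Mc]. By (L1) it is generated by the $e^\alpha$ with $\alpha\in\Delta$.

Let $\theta\in O(\hat\Lambda)$ be the standard central lift of $-1$. We also write $\sigma$ for a lift of $\sigma$ of order $\ell$ in $O(\hat\Lambda)$, taking $\sigma=\theta$ if $\ell=2$. Put
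$$\mathsf N=\sum_{i=0}^{\ell-1}\sigma^i,\qquad E^\lambda=\mathsf Ne^\lambda\quad(\lambda\ne0).$$
Then $E^{\sigma\lambda}=\pm E^\lambda$. For $R=\mathbb C$, $\mathcal O$ or $k$,
$$(V_{\Lambda,R}^\sigma)_2=J_R\oplus\bigoplus_{\bar\alpha\in\bar\Delta}RE^\alpha ,\tag{2}$$
where $J_R$ is the part of lattice degree zero. We write $J=J_k$.

In weight two, the lattice-degree-zero part of $V_{\Lambda,\mathbb Z}$ has basis $\alpha_i(-1)\alpha_j(-1)\mathbf 1$ $(i\le j)$ and $\frac12(\alpha_i(-1)^2+\alpha_i(-2))\mathbf 1$, where $(\alpha_i)$ is a basis of $\Lambda$. The modes $v_1$ of these vectors act on $e^\lambda$ by $x_ix_j$ and $\binom{x_i}2$, where $x_i=(\alpha_i,\lambda)$. This identifies that part with the integer-valued polynomials on $\Lambda$ of degree at most two that vanish at $0$. A $\sigma$-invariant polynomial has no linear term. Consequently
$$J_R=\operatorname{Sym}^2(\Lambda\otimes R)^\sigma$$
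is the module of $\sigma$-invariant $R$-valued quadratic forms on $\Lambda$. Here $hh'$ stands for $h(-1)h'(-1)\mathbf 1$, and $\omega$ is the form $(\lambda,\lambda)/2$.

In weight two write $a\cdot b=a_1b$; the invariant form is given by $(a,b)\mathbf 1=a_3b$. The summand $J_R$ is the orthogonal complement of the other summands in (2). For $j\in J_R$ and $\alpha,\beta\in\Delta$,
$$j_1E^\lambda=j(\lambda)E^\lambda,\qquad (E^\alpha,E^{-\alpha})=\pm\ell,\qquad (hh',\omega)=(h,h'),\tag{3}$$
$$E^\alpha\cdot E^\beta=\pm E^{\alpha+\beta}\quad\text{if }(\alpha,\beta)=-2\text{ and }\beta\notin\langle\sigma\rangle\alpha .\tag{4}$$
For (4), note that the numbers $(\alpha,\sigma^i\beta)$ sum to zero and are at most 2. So only the one with $i=0$ is $\le-2$.

### The Monster

Let $z\in\mathbb M$ be of class $\ell B$, and put $C=C_{\mathbb M}(z)$ and $Q=O_\ell(C)$.

**(M1)** $Q$ is extraspecial of type $2^{1+24}_+$, resp. $3^{1+12}_+$, and $C/Q$ is $Co_1$, resp. $2.Suz$. There is an isomorphism $(V^\natural)^z\cong V_\Lambda^\sigma$ under which $C/\langle z\rangle$ becomes $C_{\operatorname{Aut}V_\Lambda}(\sigma)/\langle\sigma\rangle$. The subgroup $Q/\langle z\rangle$ becomes $\operatorname{Hom}(\bar\Lambda,\mu_\ell)$, acting through the lattice grading, and $C/Q=H/\langle\sigma\rangle$ [FLM, CLS].

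**(M2)** The elements of class $\ell B$ in $Q\setminus\langle z\rangle$ map onto a single $C$-orbit in $Q/\langle z\rangle$, of length $8292375$, resp. $465920$. For $\ell=2$, the other nonzero singular vectors of $Q/\langle z\rangle$ number $98280$ [Co, W2].

**(M3)** $\mathbb M$ has trivial Schur multiplier and trivial outer automorphism group. It has no proper subgroup of index at most $10^6$ [ATLAS]. Every nontrivial representation of $\mathbb M$, over any field, has dimension at least $196882$ [GS, J].

The eigenvalues in (L5) can be checked from the character table of $\mathbb M$. An element $x\in Q\setminus\langle z\rangle$ has trace zero on the faithful irreducible representations of $Q$. So its trace on $V^\natural_2$ is $\dim J+\sum_{\psi\in\bar\Delta}\psi(x)$. Here $\dim J$ is $300$, resp. $144$, and the traces are $4372,\,276$, resp. $783,\,54$.

Call $A=\langle z,x\rangle$ *good* if $x\in Q\setminus\langle z\rangle$ has class $\ell B$. Each $xz^i$ is $Q$-conjugate to $x$, so all nontrivial elements of $A$ are conjugate to $z$ in $\mathbb M$. Every character of $A$ has a nontrivial kernel, so every $kA$-module $X$ satisfies
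$$X=\sum_{1\ne a\in A}X^a.\tag{5}$$

**Lemma 2.1.** *(a) Every maximal subgroup of $Q$ contains a good subgroup.*

*(b) If $A$ is good and $1\ne a\in A$, then $z\in Q_a:=O_\ell(C_{\mathbb M}(a))$.*

*Proof.* (a) Maximal subgroups correspond to hyperplanes of $Q/\langle z\rangle$. For $\ell=2$ a hyperplane has at least $2^{22}>98281$ singular vectors. For $\ell=3$ it has $3^{11}>65521$ vectors. Now apply (M2).

(b) Let $r=23$, resp. $11$. The orbit length in (M2) is prime to $r$, so some element of order $r$ in $C$ stabilizes the coset $x\langle z\rangle$. It therefore centralizes $A$. The group $C_{\mathbb M}(a)/Q_a$ has no element of order $\ell r$ [ATLAS], so $z$ has trivial image in it. ∎

## 3. Three lemmas on the Leech lattice

**Lemma 3.1.** *Let $X=-X\subset\Delta$ contain $\alpha+\beta$ whenever $\alpha,\beta\in X$ and $(\alpha,\beta)=-2$. If $|\Delta\setminus X|<\frac{13}{36}|\Delta|$, then $X=\Delta$.*

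*Proof.* Suppose $Y=\Delta\setminus X$ has density $\rho>0$. The neighbours of $\gamma\in Y$ fall into pairs $\{\alpha,\gamma-\alpha\}$ with inner product $-2$, and each pair meets $Y$. If $\mathcal A$ is the adjacency operator, (L2) gives
$$2300|Y|\le\langle\mathcal A1_Y,1_Y\rangle\le\bigl(4600\rho+1000(1-\rho)\bigr)|Y|.$$
Thus $\rho\ge13/36$. ∎

**Lemma 3.2.** *If $j\in J$ vanishes on $\Delta$, then $j=0$ when $p$ is odd, and $j\in k\omega$ when $p=2$.*

*Proof.* For odd $p$, the equations $j(f_r\pm f_s)=0$ show that $j$ is diagonal and that $j(f_r)+j(f_s)=0$ for all $r\ne s$. Hence $j=0$.

For $p=2$, let $b$ be the polar form of $j$. If $\alpha,\beta$ are adjacent, then $\alpha-\beta\in\Delta$, so $b(\alpha,\beta)=0$. Modulo 2, the neighbours of $\alpha$ span a $Co_2$-stable subspace of $\alpha^\perp$ properly containing $\langle\alpha\rangle$. By (L3) they span $\alpha^\perp$, so $b(\alpha,\cdot)=t_\alpha(\alpha,\cdot)$ for some $t_\alpha\in k$.

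For adjacent $\alpha,\beta$, comparing this identity for $\alpha$, $\beta$ and $\alpha-\beta$ gives $t_\alpha=t_\beta$. So $t_\alpha=t$ is constant. Then $j-t\omega$ is additive on $\Lambda$ and vanishes on $\Delta$, so it is zero. ∎

Put $L=\Lambda/p\Lambda$. This is a vector space over the field $F=\mathbb F_p[\sigma]$, which is $\mathbb F_p$, resp. $\mathbb F_4$. For $\ell=3$, the two eigenspaces $\mathfrak h_\pm$ of $\sigma$ in $\mathfrak h$ are totally isotropic and dual to each other. Define $\mathcal P\subset J$ by
$$\mathcal P=\{h^2:(h,h)=0\},\quad\text{resp.}\quad\mathcal P=\{hh':h\in\mathfrak h_+,\ h'\in\mathfrak h_-,\ (h,h')=0\}.$$

**Lemma 3.3.** *(a) If $x,y\in L$ and $j(x)=j(y)$ for all $j\in\mathcal P$, then $y\in\langle\sigma\rangle x$.*

*(b) For $j\in\mathcal P$, the operator $j_1-j(\lambda)$ is locally nilpotent on the part of $V_{\Lambda,k}$ of lattice degree $\lambda$.*

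*Proof.* (a) For $\ell=2$, the quadratic form $(h,x)^2-(h,y)^2$ vanishes on the quadric $(h,h)=0$, so it is a multiple of $(h,h)$. Its rank is at most 2, so it is zero. Hence $y=\pm x$.

For $\ell=3$, the bilinear form $(h,x)(h',x)-(h,y)(h',y)$ on $\mathfrak h_+\times\mathfrak h_-$ is likewise a multiple of the pairing, and hence zero. Thus $x_+\otimes x_-=y_+\otimes y_-$. The spaces $\mathfrak h_\pm$ are $L\otimes_Fk$ for the two embeddings of $F$ in $k$. So $y\in F^\times x=\langle\sigma\rangle x$.

(b) For $j=hh'$ we have
$$j_1=h(0)h'(0)+\sum_{n>0}\bigl(h(-n)h'(n)+h'(-n)h(n)\bigr).$$
All the modes here commute, because $h,h'$ span a totally isotropic subspace. In the $r$-th power of the sum we may therefore move $r$ annihilation operators to the right. So the sum is locally nilpotent. ∎

## 4. Generation in weight two

**Proposition 4.1.** *$V_{\Lambda,k}^\sigma$ is generated by its weight two subspace.*

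*Proof.* Let $W$ be the subalgebra generated by that subspace. Write $V_{\Lambda,k}=\bigoplus_{x\in L}S^x$ for the grading by lattice degree modulo $p$, with projections $\pi_x$.

The space $W$ is graded and stable under $j_1$ for all $j\in\mathcal P$. By Lemma 3.3, the projections onto generalized eigenspaces of these operators separate the $\langle\sigma\rangle$-orbits in $L$. So $W$ is stable under $\sum_{x\in o}\pi_x$ for every orbit $o$. Nonzero orbits are free, so for $x\ne0$ we have
$$W^x:=\pi_xW=\{w\in S^x:\mathsf Nw\in W\}.$$

*Step 1. If $\alpha\in\Delta$ and $x\in L$ are $F$-linearly independent in $L$, then $e^\alpha_nW^x\subset W^{x+\alpha}$ for all $n$.*

Indeed, $\sigma^i\alpha+\sigma^jx=\alpha+x$ forces $\sigma^i=\sigma^j=1$. So $e^\alpha_nw=\pi_{x+\alpha}(E^\alpha_n\,\mathsf Nw)$ for $w\in W^x$.

*Step 2. Let $r\in\{1,2\}$ and $\alpha_1,\dots,\alpha_r\in\Delta$. Suppose $x$ and $y=x+\sum\alpha_i$ are nonzero in $L$. Put $\mathcal Y=Y(e^{\alpha_r},z_r)\cdots Y(e^{\alpha_1},z_1)$. Then for $w\in W^x$, all coefficients of $\mathcal Yw$ lie in $W^y$.*

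Since $\dim_FL\ge12$, we can choose $\beta\in\Delta$ outside the $F$-span of $x,\alpha_1,\dots,\alpha_r$. Step 1 applies to each successive operator in
$$Y(e^{-\beta},u)\,\mathcal Y\,Y(e^\beta,v)\,w,$$
so the coefficients of this series lie in $W^y$. Let $\varphi$ be a linear functional vanishing on $W^y$. By locality, for large $m$,
$$\prod_i(u-z_i)^m\cdot\varphi\bigl(\mathcal Y\,Y(e^{-\beta},u)Y(e^\beta,v)w\bigr)=0 .$$
Both factors lie in the field $k((z_r))\cdots((z_1))((u))((v))$, so the second factor is zero. The same holds with $\beta$ replaced by $-\beta$.

Now $e^{-\beta}_3e^\beta=\pm\mathbf 1$. By the formula for the modes of an iterate, $w$ is a finite linear combination of vectors $e^{\mp\beta}_se^{\pm\beta}_tw$. Hence $\varphi(\mathcal Yw)=0$, which proves Step 2.

*Step 3. We have $W^x=S^x$ for all $x\neq 0$.*

Put
$$W'=\{w\in S^0: e^\alpha_nw\in W^\alpha\text{ for all }\alpha\in\Delta,\ n\in\mathbb Z\}.$$
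Then $\mathbf 1\in W'$, because $e_n^\alpha\mathbf 1=\pi_\alpha(E_n^\alpha\mathbf 1)$. The space $W'\oplus\bigoplus_{x\ne0}W^x$ is stable under all $e^\alpha_n$. On $W'$ this holds by definition. On $W^x$, use Step 2 with $r=1$ if $x+\alpha\ne0$, and with $r=2$ if $x+\alpha=0$. The $e^\alpha$ generate $V_{\Lambda,k}$, so this space is all of $V_{\Lambda,k}$.

*Conclusion.* Step 3 gives $\mathsf NS^x\subset W$ for $x\ne0$. The space $S^0$ is spanned by $\mathbf 1$ and the vectors $e^\alpha_nw$ with $w\in S^{-\alpha}$. For these,
$$\mathsf N(e^\alpha_nw)=\pi_0(E^\alpha_n\,\mathsf Nw)\in W .$$
Thus $W\supset\mathsf NV_{\Lambda,k}=V_{\Lambda,k}^\sigma$. ∎

**Proposition 4.2.** *The isomorphism in (M1) identifies $(V\otimes\mathcal O)^z$ with $V^\sigma_{\Lambda,\mathcal O}$. Hence $(V\otimes k)^z=V^\sigma_{\Lambda,k}$.*

*Proof.* Both are self-dual $\mathcal O$-forms of $V_\Lambda^\sigma$, being orthogonal direct summands of self-dual forms. By (1), the decomposition (2) is the decomposition into $Q$-eigenspaces. So
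$$(V_2\otimes\mathcal O)^z=J'\oplus\bigoplus_{\bar\alpha}\mathcal O\,t_\alpha E^\alpha,$$
where $t_\alpha\in\mathbb C^\times$ and $J'$ is a self-dual lattice in $J_{\mathbb C}$.

By self-duality and (3), $t_\alpha t_{-\alpha}$ is a unit. The automorphism $\theta$ is induced by an element of $C$ and sends $E^\alpha$ to $\pm E^{-\alpha}$, so $t_\alpha/t_{-\alpha}$ is also a unit. Thus $t_\alpha$ is a unit.

For $j\in J'$, the operator $j_1$ preserves an $\mathcal O$-lattice in each weight. So its eigenvalues $j(\lambda)$, for $\lambda\in\Lambda$, lie in $\mathcal O$. Therefore $J'\subset J_{\mathcal O}$, and equality follows from self-duality.

The two forms thus agree in weight two. By Proposition 4.1 and Nakayama's lemma, $V^\sigma_{\Lambda,\mathcal O}$ is generated in weight two, so it is contained in $(V\otimes\mathcal O)^z$. Self-duality again gives equality. ∎

**Proof of Theorem B.** By Propositions 4.1 and 4.2, $(V\otimes k)^a$ is generated in weight two for every conjugate $a$ of $z$. By (5), so is $V\otimes k$. Let $V'\subset V$ be the subalgebra generated by $V_2$. Each finitely generated abelian group $V_n/V'_n$ vanishes modulo every prime, so it is zero. ∎

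## 5. The Griess algebra modulo $p$

Let $B=V_2\otimes k$. Automorphisms of $B$ and of its subalgebras are required to preserve the product and the form. Let $\Gamma\subset GL(B)$ be the automorphism group scheme of $B$. By Proposition 4.2, $B^z$ is the algebra (2).

Put $\delta=0$ if $p$ is odd, and $\delta(b)=(b,\omega)\omega$ if $p=2$. In characteristic 2 we have $\omega\ne0$, but
$$\omega\cdot b=2b=0,\qquad(a\cdot b,\omega)=2(a,b)=0,\qquad(\omega,\omega)=12=0 .$$
Hence $U=\{1+t\delta\}$ is a closed subgroup of $\Gamma$ that commutes with $\mathbb M$. It is trivial for odd $p$, and isomorphic to $\mathbb G_a$ for $p=2$. It fixes every $E^\alpha$.

**Proposition 5.1.** *Let $R=k$ or $k[\epsilon]/(\epsilon^2)$. Let $g$ be an automorphism of $B^z\otimes R$ that commutes with a maximal subgroup $Q_0$ of $Q$. Then $gE^\alpha=c_\alpha E^\alpha$ with $c_\alpha^\ell=1$ for all $\alpha\in\Delta$. Moreover $g=1+t\delta$ on $J\otimes R$ for some $t\in R$.*

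*Proof.* Write $Q_0=\ker\psi$ with $0\ne\psi\in\bar\Lambda$. Then $g$ preserves the grading of (2) by $\bar\Lambda/\langle\psi\rangle$. Let $X$ be the set of $\alpha\in\Delta$ such that $g$ preserves both $RE^\alpha$ and $RE^{-\alpha}$.

The set $X$ contains every $\alpha$ for which $\bar\alpha+\langle\psi\rangle$ contains no other element of $\bar\Delta\cup\{0\}$. By (L5), the remaining $\alpha$ have density at most
$$\frac{4600+1}{98280},\quad\text{resp.}\quad\frac{2(8559+1)}{65520}.$$
Both numbers are less than $13/36$.

Next, $X$ satisfies the closure condition of Lemma 3.1. This follows from (4) unless $\ell=3$ and $\beta\in\langle\sigma\rangle\alpha$. In that case $\alpha+\beta\in-\langle\sigma\rangle\alpha\subset X$. Hence $X=\Delta$.

So $gE^\alpha=c_\alpha E^\alpha$ for all $\alpha$. By (3) and (4),
$$c_{\sigma\alpha}=c_\alpha,\qquad c_\alpha c_{-\alpha}=1,\qquad c_{\alpha+\beta}=c_\alpha c_\beta\ \text{ for }\alpha,\beta\text{ as in (4)}.\tag{6}$$
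For $\ell=2$ this gives $c_\alpha^2=1$. For $\ell=3$, choose a common neighbour $\gamma$ of the adjacent vertices $\alpha$ and $-\sigma^2\alpha$. It lies outside the plane spanned by $\alpha$ and $\sigma\alpha$. The vectors $\gamma-\alpha$ and $\gamma-\alpha-\sigma\alpha=\gamma+\sigma^2\alpha$ belong to $\Delta$, so (6) gives
$$c_\gamma=c_{\gamma-\alpha}c_\alpha=c_{\gamma+\sigma^2\alpha}c_\alpha^2=c_\gamma c_\alpha^3 .$$
Thus $c_\alpha^3=1$.

Finally, $g$ preserves $J\otimes R$, which is the orthogonal complement of the $E^\alpha$. Applying $g$ to $j\cdot E^\alpha=j(\alpha)E^\alpha$ shows that $gj-j$ vanishes on $\Delta$. For odd $p$, Lemma 3.2 finishes the proof.

For $p=2$, Lemma 3.2 gives $gj=j+f(j)\omega$ with $f$ linear. Since $g$ preserves the form, $f(j)(j',\omega)=f(j')(j,\omega)$ for all $j,j'$. Choosing $j'$ with $(j',\omega)=1$ gives $g=1+f(j')\delta$ on $J\otimes R$. ∎

**Proposition 5.2.** *$\operatorname{Lie}\Gamma=k\delta$. Hence $\Gamma$ is smooth with identity component $U$.*

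*Proof.* First consider the Lie algebra of the automorphism group scheme of $B^z$. It is spanned by eigenvectors $D$ of $Q/\langle z\rangle$, and each eigenvector commutes with a maximal subgroup of $Q$. Apply Proposition 5.1 to $1+\epsilon D$. From $c_\alpha^\ell=1$ and $c_\alpha\equiv1\bmod\epsilon$ we get $c_\alpha=1$. So this Lie algebra is $k\delta|_{B^z}$. The same holds for every conjugate of $z$.

Now suppose that the $\mathbb M$-module $(\operatorname{Lie}\Gamma)/k\delta$ is nonzero. By (5) it has a nonzero $z$-fixed vector, and hence a $Q$-eigenvector. By Maschke's theorem this lifts to an eigenvector $D\in\operatorname{Lie}\Gamma\setminus k\delta$. By Lemma 2.1(a), $D$ commutes with a good subgroup $A$.

The first paragraph gives $D|_{B^a}=t_a\delta|_{B^a}$ for each $1\ne a\in A$. If $p=2$, then $\delta|_{B^A}\ne0$, since $B^A$ is nondegenerate and contains $\omega$. So in all cases we may take the $t_a$ to be equal. By (5), $D\in k\delta$, a contradiction.

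Thus $\dim\operatorname{Lie}\Gamma=\dim U\le\dim\Gamma$, and the last assertion follows. ∎

So $G=\Gamma(k)/U(k)$ is finite. It contains $\mathbb M$, because $\mathbb M$ is simple and $z$ acts nontrivially on $B$.

The group $G$ acts faithfully on $B^U$. This is clear for odd $p$. For $p=2$ we have $B^U=\omega^\perp$. An isometry $g$ fixing $\omega^\perp$ pointwise satisfies $(g-1)B\subset k\omega$, so it lies in $U(k)$.

**Proposition 5.3.** *We have $C_G(\mathbb M)=1$, and $C_G(Q_0)$ is an $\ell$-group for every maximal subgroup $Q_0$ of $Q$.*

*Proof.* Let $K=\mathbb M$ or $Q_0$, and let $g\in\Gamma(k)$ represent an element of $C_G(K)$. Taking commutators with $g$ gives a homomorphism $K\to U(k)$. It is trivial, because $U(k)$ is abelian of exponent dividing $p$. So $g$ commutes with $K$. By Proposition 5.1 we may change $g$ by an element of $U(k)$ so that
$$g|_J=1,\qquad gE^\alpha=c_\alpha E^\alpha,\qquad c_\alpha^\ell=1 .$$

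Suppose $K=\mathbb M$. Since $C$ permutes the lines $kE^\alpha$ transitively, $c_\alpha$ is constant. By (6) it equals 1. So $g$ is trivial on $B^z$ and on all its $\mathbb M$-conjugates. By (5), $g=1$.

Suppose $K=Q_0$. Then $h=g^\ell$ is trivial on $B^z$ and commutes with a good subgroup $A\subset Q_0$. Fix $1\ne a\in A$, and use the decomposition (2) for $a$ in place of $z$:
$$B^a=J_a\oplus\bigoplus kE_a^\alpha .$$
By Lemma 2.1(b), $z\in Q_a$, so $J_a=B^{Q_a}\subset B^z$. Thus $h$ fixes $J_a$ pointwise, and it preserves the joint eigenspaces of $J_a$ on $\bigoplus kE^\alpha_a$.

Two minimal vectors that are congruent modulo $p\Lambda$ agree up to sign. So by Lemma 3.3(a), these joint eigenspaces are the spaces $kE_a^\alpha+kE_a^{-\alpha}$. For $\ell=2$ they are lines. For $\ell=3$, either $z$ fixes both $E_a^{\pm\alpha}$, in which case $h$ does too, or $z$ has distinct eigenvalues on them. In every case $h$ preserves each line $kE^\alpha_a$.

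Hence $h|_{B^a}$ commutes with $Q_a$, and Proposition 5.1 gives $h^\ell=1$ on $B^a$. By (5), $g^{\ell^2}=1$. ∎

## 6. Identifying the finite group

**Proposition 6.1.** *Let $G\subset GL_d(k)$ be a finite group containing $\mathbb M$, with $d\le196884$. Suppose that $C_G(\mathbb M)=1$ and that $C_G(Q_0)$ is an $\ell$-group for every maximal subgroup $Q_0$ of $Q$. Then $G=\mathbb M$.*

*Proof.* For a prime $r\ne p$, an elementary abelian $r$-subgroup of $G$ is diagonalizable, so it has rank at most $d$. We call this the rank bound.

*Reduction to an almost simple group.* If an elementary abelian $\ell$-group acts on a group of order prime to $\ell$, the latter is generated by the fixed points of the subgroups of index at most $\ell$ [KS, §8.3]. Suppose $N\ne1$ is normal in $G$ and has order prime to $\ell$. The action of a good subgroup shows that $C_N(z)\ne1$. The action of $Q/\langle z\rangle$ on $C_N(z)$ then gives $C_N(Q_0)\ne1$ for some $Q_0$, a contradiction.

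Suppose $N$ is a normal elementary abelian $\ell$-subgroup. Then $\mathbb M$ permutes its at most $d$ eigenspaces, and does so trivially by (M3). So $N\subset C_G(\mathbb M)=1$.

The socle of $G$ is therefore a product $T_1\times\dots\times T_m$ of nonabelian simple groups of order divisible by $\ell$. The rank bound gives $m\le d$, so $\mathbb M$ normalizes each $T_i$. It acts faithfully on $T_i$, since $C_G(\mathbb M)=1$. It acts by inner automorphisms, since $\operatorname{Out}T_i$ is solvable. So each $T_i$ contains a copy of $\mathbb M$.

By (M3), applied to composition factors, a faithful representation of $\mathbb M\times\mathbb M$ has dimension at least $2\cdot196882>d$. Thus $m=1$, and $\mathbb M\le T\le G\le\operatorname{Aut}T$ for a simple group $T$. We now go through the classification.

*Alternating groups.* If $T=A_n$, then $n>10^6$ by (M3). So $T$ has $\ell$-rank at least $\lfloor n/4\rfloor>d$, contrary to the rank bound.

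*Exceptional groups of Lie type.* These groups, including the Suzuki, Ree and Tits groups, have faithful projective representations of dimension at most 248. This contradicts (M3).

*Classical groups.* Let $T$ be classical in characteristic $r$, with natural module of dimension $n$. Let $I$ be the corresponding general linear, unitary, symplectic or orthogonal group. Let $\Omega$ be its derived group, so that $T$ is $\Omega$ modulo scalars. By (M3), $\mathbb M$ lifts to $\Omega$ and $n\ge196882$.

The unipotent radical of the stabilizer of a maximal totally singular subspace contains an elementary abelian $r$-group of rank at least $\binom w2$, where $w\ge n/2-1$. (In the linear case, use a subspace of dimension $\lfloor n/2\rfloor$.) The rank bound therefore forces $r=p$.

Let $X$ be the natural module, with scalars extended to $k$. The group $Q$ acts nontrivially on $X^z$. Otherwise, for a good subgroup $A$ and $1\neq a\in A$, we would have $X^z\subset X^a$, with equality by dimension. Then (5) would give $X=X^z$.

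So the set $\Psi\subset\bar\Lambda$ of nontrivial characters of $Q/\langle z\rangle$ occurring in $X^z$ is nonempty. It is $C$-stable, so $|\Psi|\ge65520$ by (L4). View its elements as complex characters and put $s(x)=\sum_{\psi\in\Psi}\psi(x)$. The mean of $|s(x)|^2$ over $Q/\langle z\rangle$ is $|\Psi|$. The orbit in (M2) makes up more than a third of $Q/\langle z\rangle$, so some $x\in Q$ of class $\ell B$ satisfies
$$|s(x)|\le\sqrt{3|\Psi|}\le|\Psi|/3 .$$
Then $\psi(x)\ne1$ for at least $|\Psi|/3$ of the characters $\psi\in\Psi$. Hence
$$\dim[X,z]=\dim[X,x]\ge21840>5\cdot4096 .$$

The module $[X,z]$ is a sum of faithful irreducible $Q$-modules. There is one of these, of dimension 4096, resp. two, of dimension 729. So one of them occurs with multiplicity at least 6.

The centralizer in $I$ of a subgroup of order prime to $p$ is a product of general linear, unitary, symplectic and orthogonal groups in characteristic $p$. Their dimensions are the multiplicities of the absolutely irreducible constituents. Thus $p^2$ divides $|C_I(Q)|$. The $p$-part of $|I:\Omega|$ is at most 2, and scalars have order prime to $p$. So $p$ divides $|C_T(Q)|$. This is impossible, because $C_T(Q)\subset C_G(Q_0)$ is an $\ell$-group.

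*Sporadic groups.* Hence $T$ is sporadic, and $T=\mathbb M$ by order. Since $\operatorname{Out}\mathbb M=1$, we get $G=\mathbb M$. ∎

**Proof of Theorem C.** By Propositions 5.3 and 6.1, $\Gamma(k)/U(k)=\mathbb M$. By Proposition 5.2, $\Gamma$ is smooth with identity component $U$. The subgroups $\mathbb M$ and $U$ commute, so $\Gamma=\mathbb M\times U$ as group schemes. ∎

## 7. Proof of Theorem A

Let $\mathcal G(R)=\operatorname{Aut}_R(V\otimes R)$. This functor is a closed subgroup scheme of $\prod_nGL(V_n)$. By Theorem B, the matrix entries of $g^{\pm1}$ on $V_n$ are integral polynomials in the entries of $g^{\pm1}$ on $V_2$. So $\mathcal G$ is a closed subgroup scheme of $GL(V_2)$, and in particular has finite type over $\mathbb Z$.

We have $\mathbb M\subset\mathcal G_k\subset\Gamma=\mathbb M\times U$. For odd $p$ this gives $\mathcal G_k=\mathbb M$. For $p=2$ the same conclusion follows from the next lemma.

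**Lemma 7.1.** *Let $p=2$, let $R$ be a commutative $k$-algebra, and let $g\in\mathcal G(R)$ restrict to $1+t\delta$ on $B\otimes R$. Then $t=0$.*

*Proof.* By Theorem B, $g$ commutes with $\mathbb M$. Choose $\lambda\in\Lambda$ of norm 6. Its class in $\bar\Lambda$ is nonzero, and by (1) it contains no minimal vector. So the $Q$-eigenspace of $(V_3\otimes R)^z$ with character $\bar\lambda$ has a basis of vectors $E^\mu$ with $\mu$ of norm 6.

Write $gE^\lambda=\sum_\mu r_\mu E^\mu$. The $r_\mu$ generate the unit ideal, since $g$ is invertible. For $j\in J$, apply $g$ to $j_1E^\lambda=j(\lambda)E^\lambda$. The operator $\omega_1$ acts in weight three by $3=1$, so
$$r_\mu\bigl(j(\mu)+t\,(j,\omega)-j(\lambda)\bigr)=0\quad\text{for all }\mu .$$
Given $\mu$, choose $0\ne h\in\mathfrak h_+$ orthogonal to $\lambda$ and $\mu$, and $h'\in\mathfrak h_-$ with $(h,h')=1$. Taking $j=hh'$ gives $r_\mu t=0$. Hence $t=0$. ∎

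It remains to pass from the fibres to $\mathbb Z$. The homomorphism $\mathbb M\to\mathcal G$ gives a map of coordinate rings $\phi:\mathbb Z[\mathcal G]\to\mathbb Z^{\mathbb M}$. We have shown that $\phi$ is an isomorphism modulo every prime. Its cokernel is a finitely generated abelian group, so $\phi$ is surjective.

Let $\mathfrak a=\ker\phi$. Since $\mathbb Z^{\mathbb M}$ is flat over $\mathbb Z$, we have $\mathfrak a=p\mathfrak a$ for all $p$. The ring $\mathbb Z[\mathcal G]$ is finitely generated over $\mathbb Z$, so it is Noetherian and each of its maximal ideals contains a prime number. By Nakayama's lemma, $\mathfrak a$ vanishes at every maximal ideal. Thus $\mathfrak a=0$, and $\mathcal G$ is the constant group scheme $\mathbb M$.

The assertion about derivations is the case of the dual numbers over a field. ∎

## 8. Uniqueness of the self-dual form

We use the following case of Kempf's theorem [K, Theorem 3.4 and Corollary 3.5]. Let $GL(B)$ act linearly and algebraically on a finite-dimensional $k$-vector space, and suppose that the orbit of $x$ is not closed. Then there is a nontrivial cocharacter $\nu$ such that $\lim_{t\to0}\nu(t)x$ exists, and the stabilizer of $x$ preserves the filtration of $B$ by the subspaces of $\nu$-weight $\ge i$.

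**Proposition 8.1.** *$V\otimes\mathcal O$ is the only self-dual $\mathcal O$-form of $V^\natural$.*

*Proof.* Let $V'$ be a self-dual $\mathcal O$-form. By Theorem B and self-duality, it suffices to prove that $V'_2=V_2\otimes\mathcal O$.

Let $x$ be the tuple of four tensors on $V^\natural_2$ consisting of the product, the bilinear form, the inverse of the form, and the homogeneous polynomial
$$P(b)=\det\bigl(b_1|_{V^\natural_\ell}\bigr).$$
All four are integral with respect to both lattices. Let $\bar x$ be the reduction of $x$ with respect to $V_2\otimes\mathcal O$.

*The $GL(B)$-orbit of $\bar x$ is closed.* Otherwise take $\nu$ from Kempf's theorem, and let $B_+$ be the sum of its positive weight spaces. This subspace is $\mathbb M$-stable. The existence of the limit has three consequences:

- The form and its inverse both have limits, so the weights sum to zero. Hence $B_+\ne0$.
- The form has a limit, so $B_+$ is totally isotropic. Hence $\dim B_+\le98442$.
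- $P$ has a limit, so $P$ vanishes on $B_+$.

By (M3), $\mathbb M$ acts trivially on $B_+$. But $B^{\mathbb M}\subset J^H$, and $J^H=k\omega$ by (L4) and Schur's lemma. So $\omega\in B_+$. This contradicts $P(\omega)=\ell^{\dim V^\natural_\ell}\ne0$.

*The lattices agree.* The transition matrix between the two lattices is defined over a finite extension of $\mathbb Q_p$; let $\pi$ be a uniformizer of that extension. By elementary divisors, there are a basis $(b_i)$ of $V_2\otimes\mathcal O$ and integers $m_i$ such that $(\pi^{-m_i}b_i)$ is a basis of $V'_2$. Define $\nu(t)b_i=t^{m_i}b_i$.

Both $x$ and $\nu(\pi)x$ are integral in the basis $(b_i)$. So the components of $x$ of negative $\nu$-weight vanish in $k$, and $\lim_{t\to0}\nu(t)\bar x$ exists. This limit is fixed by $\nu$, and it lies in the orbit of $\bar x$ because that orbit is closed.

A conjugate of $\nu(k^\times)$ therefore lies in $\Gamma(k)$. By Proposition 5.2, $\Gamma$ contains no nontrivial torus. Hence all $m_i$ are zero. ∎

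**Proof of Theorem D.** Let $V'$ be a self-dual $\mathbb Z$-form. Apply Proposition 8.1 for every $p$ and every isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$. The intersection of all the resulting rings $\mathcal O$ is the ring of algebraic integers. So the transition matrix between $V_2$ and $V'_2$, and its inverse, have entries in the ring of integers $\mathcal O_K$ of a finite Galois extension $K/\mathbb Q$. Put
$$\mathcal B=\mathcal O_KV_2=\mathcal O_KV_2'.$$

Each $\gamma\in\operatorname{Aut}\mathbb C$ acts semilinearly on $V^\natural$ in two ways, one fixing $V$ and one fixing $V'$. The two actions differ by a graded linear automorphism, that is, by an element $m_\gamma\in\mathbb M$.

Suppose $\gamma|_K$ lies in the inertia group of a prime $\mathfrak p$. Both actions are then trivial on $\mathcal B/\mathfrak p\mathcal B$, so $m_\gamma$ is trivial there. Since $\mathbb M$ acts faithfully on this reduction, $m_\gamma=1$.

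By Minkowski's theorem, the inertia groups generate $\operatorname{Gal}(K/\mathbb Q)$. So the two Galois actions on $\mathcal B$ coincide, and taking invariants gives $V_2'=V_2$. Theorem B now gives $V\subset V'$, and self-duality gives $V=V'$. ∎
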